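# A polynomial grid theorem for cliquewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a single transduction of monadic second-order logic with parity (C₂MSO) produces the $g\times g$ grid from every graph whose cliquewidth exceeds a fixed polynomial in $g$. On ordered graphs parity is not needed and the polynomial is quadratic, which is optimal. Under a standard hardness hypothesis, it follows that C₂MSO model checking can be tractable on the colorings of a graph class only if the class has polylogarithmic cliquewidth.

## 1 Introduction

The role of treewidth in logic rests on two facts. Graphs of small treewidth admit efficient model checking of monadic second-order logic (MSO) [Cou90], and graphs of large treewidth contain large grid minors [RS86]. The second fact holds with polynomial bounds [CC16]. Obstructions of polynomial size also give a converse to the first: under complexity and effectiveness assumptions, MSO with edge-set quantifiers is intractable on subgraph-closed classes of superpolylogarithmic treewidth [KT10].

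For dense graphs, the first fact holds with cliquewidth in place of treewidth [CMR00]. This paper gives a polynomial counterpart of the second.

**Transductions.** In dense graphs, minors can be replaced by *transductions*. These color the vertices of a graph and then define a new graph by fixed formulas. Gajarský, Pilipczuk and Toruńczyk [GPT22] conjectured that every class of unbounded cliquewidth transduces subdivisions of all walls in first-order logic. Their conjecture strengthens that of Seese [See91], a variant of which asks for an MSO transduction of all grids; see [Sie26, Section 10] for a recent account. The closest result to ours is the following theorem of Courcelle and Oum.

**Theorem 1.1** ([CO07]). *Every class of graphs of unbounded cliquewidth transduces all grids in C₂MSO.*

**Two losses.** The proof of Theorem 1.1 is far from giving polynomial bounds, for two separate reasons.

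First, it passes from cliquewidth to rankwidth. Cliquewidth can be exponential in rankwidth [CR05, Oum08], so even an optimal bound in terms of rankwidth guarantees only a grid of size logarithmic in the cliquewidth.

Second, it finds the grid through a vertex-minor. The grid theorem for vertex-minors [GKMW23] is not known to hold with polynomial bounds. Even for forcing an edgeless vertex-minor on $k$ vertices, the known bound on the number of vertices is exponential [AFF+26].

**Our results.** We avoid both losses.

**Theorem 1.2.** *There is a C₂MSO transduction $T$ such that for every $g\ge2$ and every graph $G$ of cliquewidth at least $(2g)^{278}$, the set $T(G)$ contains the $g\times g$ grid and every graph on $g$ vertices.*

Neither the transduction nor the exponent depends on a graph class. The main ingredient concerns plain MSO. The *trace* of a vertex $u$ on a set $M$ is $N(u)\cap M$.

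**Theorem 1.3.** *There is an MSO transduction $T$ such that for all $m\ge1$ and $g\ge2$ the following holds. If the vertices of $G$ have at least $16m^6g^2$ distinct traces on some set of $m$ vertices, then $T(G)$ contains the $g\times g$ grid and every graph on $g$ vertices.*

A graph with $N$ traces may have only $N+m$ vertices, so the bound is optimal up to the factor polynomial in $m$. By comparison, the Sauer–Shelah lemma guarantees only a shattered set with $N^{O(1/\log m)}$ subsets. Dreier et al. [DMM+26] proved that a class with polynomially superlinear numbers of traces transduces all graphs in first-order logic. Their formula depends on the class, and their theorem does not bound the size of the output from below.

For ordered graphs we determine the right exponent.

**Theorem 1.4.** *There are an MSO transduction $T$ and a constant $c$ such that for every $g\ge2$, every graph $G$ of cliquewidth at least $cg^2$, and every linear order $\le$ on $V(G)$, the set $T(G,\le)$ contains the $g\times g$ grid and every graph on $g$ vertices.*

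This is optimal, since there are $n$-vertex graphs of cliquewidth $\Omega(n)$.

Finally, we obtain a converse to the theorem of Courcelle, Makowsky and Rotics. It uses a weak, non-uniform, almost-everywhere form of the Exponential Time Hypothesis:

> **(H)** There is $\delta>0$ such that, for all large $g$, deciding 3-colorability of $g$-vertex graphs requires Boolean circuits of size at least $2^{g^\delta}$.

**Corollary 1.5.** *Assume (H). There is a C₂MSO sentence $\varphi$ with the following property. If $\mathscr C$ is any class of graphs and $\varphi$ can be decided in quasi-polynomial time on colored graphs from $\mathscr C$, then the $n$-vertex graphs in $\mathscr C$ have cliquewidth $(\log n)^{O(1)}$.*

Ganian et al. [GHL+14] proved a result of this kind for MSO on colored graphs, in terms of treewidth and for subgraph-closed classes. Corollary 1.5 needs no closure property and applies to dense classes.

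**Structure of the paper and order of reading.** Section 2 sketches the argument and Section 3 collects the tools. Section 4 proves Theorem 1.3, and Section 5 proves Theorem 1.2 and Corollary 1.5. Section 6 proves Theorem 1.4 and depends only on Section 3. Section 7 states what is left open.

## 2 Overview of the proof

The target is always a *square*: a set of $g^2$ vertices on which the relations "same row" and "same column" are definable. A graph of large cliquewidth contains either a small set carrying very many traces, or a large set that is well-linked with respect to cut-rank.

**Many traces.** Suppose $M$ carries far more than $|M|$ traces. We divide the vertices realizing them into many large definable pieces. An exchange argument then gives a rule by which two vertices of a piece point to an element of $M$ that distinguishes them.

Each piece can thus store a pair of elements of $M$. Since pieces are abundant, we can define arbitrary binary relations on a subset of $M$ that separates one whole piece. We store a linear hash function in this way and use its values as coordinates.

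**A well-linked set.** Two disjoint subsets of a well-linked set have the same size exactly when they extend to the row set and the column set of a suitable nonsingular matrix. Hence C₂MSO can compare their sizes. It remains to find a definable equivalence relation with many highly connected classes, because such classes can be trimmed to distinct sizes and thereby ordered.

We first try to obtain the classes from traces. If this fails, then a definable change of small rank turns the graph into one whose neighborhoods are all poorly connected to the well-linked set. There we find a definable tree of small degree and cut it into subtrees.

## 3 Preliminaries

### 3.1 Graphs

Let $G$ be a finite simple graph with vertex set $V$ and adjacency matrix $A$. All linear algebra is over $\mathbb F_2$, and sets are identified with their characteristic vectors. The *cut-rank* of $X\subseteq V$ is $\rho(X)=\operatorname{rank}A[X,V-X]$. We have $\rho(X)=\rho(V-X)\le|X|$, and [OS06]
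$$\rho(X)+\rho(Y)\ge\rho(X\cap Y)+\rho(X\cup Y),\qquad \rho(X)+\rho(Y)\ge\rho(X-Y)+\rho(Y-X).\tag{1}$$

The *cliquewidth* $\mathrm{cw}(G)$ is the least number of labels needed to build $G$ from single vertices by disjoint unions, relabelings, and complete joins between two labels.

A *decomposition* of $G$ is obtained by partitioning $V$ into two nonempty sets, its *children*, and continuing recursively down to singletons. Let $\tau(X)$ be the number of traces of vertices of $X$ on $V-X$.

**Lemma 3.1** ([Rao08]). *Every decomposition of $G$ has a member $X$ with $\tau(X)\ge\mathrm{cw}(G)/2$.*

*Proof.* Let $N$ be the maximum of $\tau$ on the decomposition. We build each $G[X]$ with its vertices labeled by their traces on $V-X$. Give the two children of $X$ disjoint sets of $N$ labels. Two label classes from different children are complete or anti-complete to each other, and each label class has a single trace on $V-X$. So joins and relabelings complete the step, using $2N$ labels. ∎

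A set $W$ is *well-linked* if $\rho(Z)\ge\min(|W\cap Z|,|W-Z|)$ for all $Z\subseteq V$. Subsets of well-linked sets are well-linked.

A *split* of $X$ is a partition $X=X_1\cup X_2$ with $\rho(X_1),\rho(X_2)<\rho(X)$. A decomposition is *greedy* if each non-singleton member $X$ is partitioned as follows. If $X$ has a split, we use one minimizing $\rho(X_1)+\rho(X_2)$. Otherwise we separate a single vertex from $X$.

The next argument is due to Oum and Seymour [OS06].

**Lemma 3.2.** *If $X$ has no split and $W\subseteq V-X$ indexes a column basis of $A[X,V-X]$, then $W$ is well-linked. Consequently, if $G$ has no well-linked set of size $r$, then all members of a greedy decomposition have cut-rank at most $r$.*

*Proof.* Let $Z\subseteq V$. After complementing $Z$ if necessary, $\rho(X\cap Z)\ge\rho(X)$. By (1),
$$\rho(Z)\ge\rho(X\cup Z)\ge\operatorname{rank}A[X,W-Z]=|W-Z|.$$
For the second assertion, splits decrease the cut-rank. A member without a split has cut-rank less than $r$, so its children have cut-rank at most $r$. ∎

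For disjoint $X,Y\subseteq V$, write $X\approx Y$ if $A[X\cup U,Y\cup U]$ is square and nonsingular for some $U\subseteq V-(X\cup Y)$. This implies $|X|=|Y|$.

The following lemma is a matrix form of Oum's linking theorem [Oum05]. We derive it from Rado's theorem [Rad42]: a finite family of sets of vectors has linearly independent representatives if and only if, for every $j$, any $j$ of the sets span dimension at least $j$.

**Lemma 3.3.** *Let $X,Y$ be disjoint. Then $X\approx Y'$ for some $Y'\subseteq Y$ if and only if $\rho(Z)\ge|X|$ whenever $X\subseteq Z\subseteq V-Y$.*

*Proof.* Suppose $U$ witnesses $X\approx Y'$. The rows $X\cup(U\cap Z)$ of the nonsingular matrix are independent. Deleting the columns $U\cap Z$ from these rows leaves a submatrix of $A[Z,V-Z]$ of rank at least $|X|$.

Conversely, let $U_0=V-(X\cup Y)$. In $\mathbb F_2^{X\cup U_0}$, let $e_u$ be the unit vectors and let $a_v$ be the restricted columns of $A$. Consider the sets $\{e_u,a_u\}$ for $u\in U_0$, together with $|X|$ copies of $\{a_y:y\in Y\}$.

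The sets indexed by $J\subseteq U_0$ span dimension at least $|J|$. Together with the vectors $a_y$ they span dimension $|J|+\rho(V-(J\cup Y))\ge|J|+|X|$. So independent representatives exist. Let $U\subseteq U_0$ and $Y'\subseteq Y$ index the selected vectors $a_v$. The other representatives are the $e_u$ with $u\in U_0-U$. Hence $A[X\cup U,Y'\cup U]$ is square and nonsingular. ∎

### 3.2 Logic

MSO quantifies over vertices and sets of vertices. C₂MSO can also test whether a set has even size. A *transduction* adds a fixed number of arbitrary unary predicates, called *colors*, and defines the vertices and edges of the output by fixed formulas. We never need to copy vertices.

We call a relation on vertices and vertex sets *definable* if it is defined in some coloring of $G$ by a formula that depends neither on $G$ nor on any numerical parameter. Any bounded number of vertex sets may be named by colors. Finitely many formulas arising in different cases can be merged into one, with extra colors indicating the case.

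We use three standard facts:

- MSO defines the transitive closure of a definable binary relation on vertices.
- MSO expresses parity for subsets of a definably linearly ordered set.
- C₂MSO expresses linear equations over $\mathbb F_2$ with definable coefficients.

A *square of order $g$* is a set that can be identified with $[g]\times[g]$, together with the two equivalence relations of agreeing in the first and in the second coordinate.

**Lemma 3.4.** *From a square of order $g$, a fixed first-order transduction produces the $g\times g$ grid and every graph on $g$ vertices.*

*Proof.* Color the diagonal and identify it with $[g]$. The two projections onto the diagonal are then definable. One further color therefore encodes any binary relation on $[g]$. Encoding the successor relation lets us define the grid on the whole square. ∎

**Lemma 3.5.** *If $W$ is well-linked, then the relation $|X|=|Y|$ on subsets of $W$ is C₂MSO-definable.*

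*Proof.* The relation $\approx$ is definable, since a matrix is square and nonsingular exactly when its rows are independent and its columns are independent. By Lemma 3.3, subsets $X,Y$ of $W$ have equal size if and only if $X-Y\approx Y-X$. ∎

**Lemma 3.6.** *Let $|P|=g^2$. If a linear order on $P$ and the relation $|X|=|Y|$ on subsets of $P$ are definable, then so is a square of order $g$.*

*Proof.* Cut $P$ into $g$ intervals of length $g$ and color their first elements. These intervals are the rows. Two elements share a column if they have equally many predecessors within their intervals. ∎

## 4 Main lemma

In this section "definable" refers to MSO. By Lemma 3.4, the following statement implies Theorem 1.3.

**Lemma 4.1.** *Let $g\ge2$ and $|M|=m\ge1$. If the vertices of $G$ have at least $16m^6g^2$ traces on $M$, then a square of order $g$ is definable.*

We begin with a way of selecting elements from sets. It is in the spirit of Courcelle's use of depth-first search trees to orient edges [Cou95].

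Let $\mathcal D_1,\dots,\mathcal D_p$ be families of nonempty subsets of $M$. A *system* consists of a set $L\subseteq M$, an injection $\iota\colon L\to[p]$, and sets $D_x\in\mathcal D_{\iota(x)}$ with $x\in D_x$ for $x\in L$. We require that the digraph on $L$ with arcs
$$y\to x\qquad\text{for } y\in(D_x\cap L)-\{x\}$$
is acyclic. Write $y\preceq x$ if it has a directed path from $y$ to $x$, possibly of length zero. Note that $x$ is the greatest element of $D_x\cap L$.

**Lemma 4.2.** *There is a system in which $D\cap L$ has a greatest element for every $i\notin\iota(L)$ and every $D\in\mathcal D_i$.*

*Proof.* Let $h(x)$ be the largest number of vertices on a directed path ending in $x$. Choose a system maximizing $\sum_{x\in L}h(x)$, and let $D\in\mathcal D_i$ with $i\notin\iota(L)$.

If $D\cap L=\emptyset$, add any $x\in D$ to $L$, with $\iota(x)=i$ and $D_x=D$. The new vertex has no incoming arc. So we obtain a system with a larger sum, a contradiction.

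Suppose $D\cap L$ has distinct maximal elements $x,y$, with $h(x)\le h(y)$. Redefine $\iota(x)=i$ and $D_x=D$. Only arcs entering $x$ change. A new cycle would contain an old path from $x$ to another element of $D\cap L$, contradicting the maximality of $x$. So we again have a system.

No old path ending in $y$ contains $x$. Hence the new height of $x$ is at least $h(y)+1>h(x)$. No other height decreases, because in any path through $x$ we may replace the part ending in $x$ by a longer one. This contradicts the choice of the system. ∎

**Lemma 4.3.** *Suppose the sets $D_x$ of a system are indexed by distinct vertices $u_x$, and the relation $\{(u_x,y):x\in L,\ y\in D_x\}$ is definable. Then $\preceq$ is definable.*

*Proof.* It suffices to recover $x$ from $u_x$. We claim that $y=x$ if and only if there is $Z\subseteq L$ such that $D_x\cap Z=\{y\}$ and $|D_z\cap Z|\ne1$ for all $z\ne x$. This condition can be expressed in terms of the indexing vertices.

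For $y=x$ take $Z=\{z:x\preceq z\}$. Then $D_x\cap Z=\{x\}$. If $z\notin Z$, then $D_z$ misses $Z$. If $z\in Z-\{x\}$, then $D_z\cap Z$ contains both $z$ and its predecessor on a path from $x$.

Conversely, given such a set $Z$, let $z$ be a minimal element of it. Then $D_z\cap Z=\{z\}$, so $z=x=y$. ∎

**Corollary 4.4.** *Every definable relation $R\subseteq V\times V$ contains a definable function with the same domain. The same holds for C₂MSO.*

*Proof.* Apply Lemmas 4.2 and 4.3 with $M=V$ to the one-member families $\{R(u)\}$, for $u$ in the domain. Map $u$ to the greatest element of $R(u)\cap L$. ∎

We also need an observation of Alon, Dietzfelbinger, Miltersen, Petrank and Tardos [ADM+99].

**Lemma 4.5.** *If $\ell\ge1$ and $S\subseteq\mathbb F_2^n$ has at least $\ell2^\ell$ elements, then some linear map sends $S$ onto $\mathbb F_2^\ell$.*

*Proof.* Let $\beta$ be the density of the complement of $S$. For a random $v$, the expected density of points $x$ with $x,x+v\notin S$ is $\beta^2$. For $v=0$ this density is $\beta\ge\beta^2$, so for some $v\ne0$ it is at most $\beta^2$. Pass to the quotient by this $v$, and repeat. After $n-\ell$ steps, the complement of the image has density at most
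$$\beta^{2^{n-\ell}}\le e^{-|S|/2^\ell}<2^{-\ell},$$
so it is empty. ∎

*Proof of Lemma 4.1.* Let $F$ be a set of $16m^6g^2$ vertices with distinct traces on $M$. For $S\subseteq M$, partition $F$ according to the traces on $S$. Call a class *large* if it has at least $4mg^2$ elements.

**Claim 1.** *For some $S$ there are at least $2m^4$ large classes.*

*Proof.* Add the elements of $M$ to $S$ one at a time. At first $F$ is a single large class, and at the end no class is large. Each step splits a class into at most two parts. If the claim fails, fewer than $2m^4\cdot2\cdot4mg^2$ vertices leave the large classes in each step. Over $m$ steps this accounts for fewer than $|F|$ vertices, a contradiction. ⌟

Fix such an $S$ and call its large classes *pieces*. Belonging to the same piece is definable. For $u,v\in F$ let $\Delta(u,v)=(N(u)\triangle N(v))\cap M$. Apply Lemma 4.2 to the families
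$$\mathcal D_Q=\{\Delta(u,v):u,v\in Q,\ u\ne v\},\qquad Q\text{ a piece}.$$

The resulting system uses at most $m$ pieces. We call the others *free*; there are at least $m^4$ of them. In each used piece, two colors name vertices $u_x,v_x$ with $D_x=\Delta(u_x,v_x)$. So $\preceq$ is definable by Lemma 4.3.

For distinct $u,v$ in a free piece, let $\operatorname{top}(u,v)$ be the greatest element of $\Delta(u,v)\cap L$. This function is definable. Let $L(Q)$ be the set of its values on a free piece $Q$. Since $\operatorname{top}(u,v)\in\Delta(u,v)$, the vertices of $Q$ have distinct traces on $L(Q)$.

**Claim 2.** *There is a free piece $Q_0$ such that every binary relation on $L(Q_0)$ is definable, by one formula and a suitable coloring.*

*Proof.* Call $(x,y)\in L\times L$ *rare* if fewer than $m^2$ free pieces $Q$ satisfy $x,y\in L(Q)$. Fewer than $m^4$ free pieces $Q$ have a rare pair in $L(Q)\times L(Q)$. Let $Q_0$ be a free piece without one.

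Let $R$ be a binary relation on $L(Q_0)$. As $|R|\le m^2$, we can greedily assign distinct free pieces $Q$ to the pairs $(x,y)\in R$ so that $x,y\in L(Q)$. In the piece assigned to $(x,y)$, use four colors to name vertices $u,v,u',v'$ with $\operatorname{top}(u,v)=x$ and $\operatorname{top}(u',v')=y$. Then $R$ consists of the pairs obtained in this way from four colored vertices in a common piece. ⌟

Let $L_0=L(Q_0)$ and $\ell=2\lceil\log_2g\rceil$. We have $2^\ell<4g^2\le|Q_0|\le2^{|L_0|}$. Hence $\ell\le|L_0|\le m$ and $|Q_0|\ge\ell2^\ell$.

Choose $I\subseteq L_0$ of size $\ell$. By Lemma 4.5, some linear map $\mathbb F_2^{L_0}\to\mathbb F_2^I$ sends the traces of $Q_0$ onto $\mathbb F_2^I$. By Claim 2, both its matrix and a linear order on $L_0$ are definable. The order gives parity, so the image $f(u)\subseteq I$ of the trace of $u\in Q_0$ is definable in MSO.

Divide $I$ into halves $I_1,I_2$. Choose $g$ subsets of each half, and color one vertex of $Q_0$ for each of the $g^2$ resulting values of $f$. Equality of $f(u)\cap I_1$ and equality of $f(u)\cap I_2$ define a square of order $g$ on these vertices. ∎

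## 5 Proof of Theorem 1.2

In this section "definable" refers to C₂MSO. Besides the main lemma we need the following statement.

**Lemma 5.1.** *If $g\ge2$ and $G$ has a well-linked set of size $2^{18}g^{46}$, then a square of order $g$ is definable.*

We first deduce the results from it.

*Proof of Theorem 1.2.* By Lemma 3.4 it suffices to define a square of order $g$. Let $r=2^{18}g^{46}$. If $G$ has a well-linked set of size $r$, apply Lemma 5.1. Otherwise Lemmas 3.1 and 3.2 give a set $X$ with $\rho(X)\le r$ and
$$\tau(X)\ge(2g)^{278}/2\ge16r^6g^2.$$
Let $M$ index a column basis of $A[X,V-X]$. Distinct rows of this matrix differ on $M$, and $1\le|M|\le r$. So Lemma 4.1 applies. ∎

*Proof of Corollary 1.5.* Let $\varphi$ say that the graph encoded in the definable square, as in Lemma 3.4, is 3-colorable. Let $G\in\mathscr C$ have $n$ vertices and cliquewidth at least $(2g)^{278}$. Fix the colors that define the square and its diagonal.

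The remaining color is the adjacency matrix of an arbitrary graph on $[g]$. Hence the algorithm for $\varphi$ yields a circuit of size $2^{(\log n)^{O(1)}}$ for 3-colorability of $g$-vertex graphs. By (H), $g\le(\log n)^{O(1)}$. ∎

*Proof of Lemma 5.1.* Set
$$s=g^2,\qquad q=16s^7,\qquad t=qs^2,\qquad w=7q^2t.$$
Since $8w\le2^{18}g^{46}$, there is a well-linked set $W$ of size $8w$. By Lemma 4.1 we may assume that every set of at most $s$ vertices carries fewer than $q$ traces.

Fix $W_0\subseteq W$ of size $w$ and let $V'=V-W_0$. For $X\subseteq V'$ define
$$\mu(X)=\min\{\rho(Z):X\subseteq Z\subseteq V'\}.$$
This function is monotone, is submodular by (1), and satisfies $0\le\mu(X)\le|X|$. So it is the rank function of a matroid. We call $\mu(X)$ the *weight* of $X$, and call $X$ *independent* if $\mu(X)=|X|$. Well-linkedness gives two facts.

- **(a)** Every subset of $W-W_0$ of size at most $w$ is independent.
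- **(b)** If $\mu(X)<w$, there is $Z$ with $X\subseteq Z\subseteq V'$, $\rho(Z)=\mu(X)$ and $|Z\cap W|\le\mu(X)$.

By Lemma 3.3, $X$ is independent if and only if $X\approx X'$ for some $X'\subseteq W_0$. Together with Lemma 3.5, this makes both independence and equality of sizes of independent sets definable. Naming an independent set of size $t$ then makes the property $\mu(X)\ge t$ definable.

**Claim 3.** *It suffices to define an equivalence relation on a subset of $V'$ that has $s$ classes of weight at least $s^2$.*

*Proof.* By matroid augmentation, choose subsets $P_1,\dots,P_s$ of distinct classes such that $|P_i|=i$ and their union is independent. Color this union, and color one element of each $P_i$. Comparing the sizes of the sets $P_i$ orders these $s$ elements. Apply Lemma 3.6. ⌟

**Refining by traces.** We choose vertices $v_1,v_2,\ldots\in V'$. Given $v_1,\dots,v_i$, let $\mathcal K_i$ be the partition of $V'$ by traces on these vertices. If there are $v\in V'$ and $K\in\mathcal K_i$ such that both $K\cap N(v)$ and $K-N(v)$ have weight at least $t$, set $v_{i+1}=v$.

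Suppose we reach $v_s$. Call a class of $\mathcal K_s$ *heavy* if its weight is at least $s^2$. As $|\mathcal K_s|<q$ and $\mu$ is subadditive, every union of classes that has weight at least $t$ includes a heavy class. Thus for every $i\le s$, some two heavy classes agree on $v_1,\dots,v_{i-1}$ and differ on $v_i$. So the number of traces of heavy classes on $\{v_1,\dots,v_i\}$ increases with $i$. There are therefore more than $s$ heavy classes, and Claim 3 applies.

Otherwise the process stops with a definable partition $\mathcal K$ of $V'$ into fewer than $q$ classes such that
$$\min\big(\mu(K\cap N(v)),\ \mu(K-N(v))\big)<t\qquad\text{for all }v\in V',\ K\in\mathcal K.\tag{2}$$
Let $a(v,K)=1$ if $\mu(K\cap N(v))\ge t$, and let $a(v,K)=0$ otherwise. Define a matrix on $V'$ by
$$B(v,u)=A(v,u)+a(v,K)\qquad\text{for }u\in K\in\mathcal K.$$
This matrix is definable, and it differs from $A[V',V']$ by a matrix of rank at most $q$. By (2), the support of each row of $B$ has weight less than $t$ within each class, and so less than $qt$ in total.

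**Claim 4.** *There is $X_0\subseteq V'$ of weight at most $6q^2t$ such that $B$ is symmetric on $V'-X_0$.*

*Proof.* Consider $K,K'\in\mathcal K$, possibly equal, with $\mu(K')\ge3t$. For $i\in\{0,1\}$ let $K^i=\{v\in K:a(v,K')=i\}$. We show that one of $K^0,K^1$ has weight less than $3t$.

If not, take independent sets $I^0\subseteq K^0$, $I^1\subseteq K^1$ and $I'\subseteq K'$, each of size $3t$. The matrix $B[I^0\cup I^1,I']$ has fewer than $t$ ones in each row. So some column $u\in I'$ has fewer than $2t$ ones. Then $u$ has more than $t$ neighbors in $I^1$ and more than $t$ non-neighbors in $I^0$, contradicting (2).

For each such pair $K,K'$, select a set $K^i$ of weight less than $3t$, and let $X_1$ be the union of the selected sets. Obtain $X_0$ from $X_1$ by adding every set $K-X_1$ of weight less than $3t$. Then $\mu(X_0)\le3q^2t+3qt\le6q^2t$.

Suppose neither $K$ nor $K'$ is contained in $X_0$. Then $a(\cdot,K')$ is constant on $K-X_1$, and $a(\cdot,K)$ is constant on $K'-X_1$. Take independent subsets $I\subseteq K-X_1$ and $I'\subseteq K'-X_1$ of size $3t$. Each of the two constants differs from fewer than a third of the entries of $A[I,I']$. So the constants are equal, which gives symmetry. ⌟

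**Finding a tree.** Let $Z_0\supseteq X_0$ be given by (b), and put $V''=V'-Z_0$. Let $H$ be the graph on $V''$ in which distinct $u,v$ are adjacent when $B(u,v)=1$. This graph is definable.

**Claim 5.** *Some component of $H$ contains at least $2w$ vertices of $W$.*

*Proof.* We have $|W\cap V''|>6w$. If the claim fails, some union $Y$ of components satisfies $2w\le|Y\cap W|<4w$. Then $\rho(Y)\ge2w$ by well-linkedness. However, $B[Y,V''-Y]=0$, so
$$\rho(Y)\le q+\rho(Z_0)+|W_0|\le q+6q^2t+w<2w,$$
a contradiction. ⌟

Choose $2w$ vertices of $W$ in this component and call them *terminals*. Let $D$ be an inclusion-minimal set that contains all terminals and induces a connected subgraph of $H$. Fix a terminal $o$, and color $D$ by the distance from $o$ in $H[D]$ modulo $3$. This makes the neighbors of a vertex in the preceding distance layer definable. By Corollary 4.4, we obtain a definable spanning tree of $H[D]$ rooted at $o$.

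**Claim 6.** *Every vertex of this tree has at most $3qt$ children.*

*Proof.* Let $c_1,\dots,c_d$ be the children of a vertex $x$. If $c_i$ is a terminal, put $z_i=c_i$. Otherwise, by the minimality of $D$, there is a terminal $z_i$ that $c_i$ separates from $o$ in $H[D]$. In both cases $z_i$ lies in the subtree of $c_i$. Let $P_i$ be the tree path from $c_i$ to $z_i$.

The vertex $c_i$ separates all of $P_i-c_i$ from $o$. For $j\ne i$, the tree connects $P_j$ to $o$ avoiding $c_i$. So $H$ has no edge between $P_i-c_i$ and $P_j$.

By (b), the neighbors of $x$ in $H$ lie in a set $Z$ with $\rho(Z)<qt$ and $|Z\cap W|<qt$. Thus at least $d-qt$ of the paths $P_i$ end outside $Z$. On each of them choose an edge $x_iy_i$ with $x_i\in Z$ and $y_i\notin Z$; note that $y_i\ne c_i$. The submatrix of $B$ with rows $x_i$ and columns $y_i$ is an identity matrix. Therefore $d-qt\le\rho(Z)+q\le2qt$. ⌟

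Now repeatedly cut off the subtree of a deepest vertex whose remaining subtree has at least $s^2$ terminals. By Claim 6, each removed subtree has at most $3qts^2$ terminals. Since $2w\ge3qts^3$, we can remove $s$ subtrees. By (a), each has weight at least $s^2$. After coloring their roots, belonging to the same removed subtree is definable. Claim 3 completes the proof. ∎

## 6 Ordered graphs

We now prove Theorem 1.4. On an ordered graph MSO expresses parity, so "definable" refers to MSO. The first step labels $\Omega(\mathrm{cw}(G))$ vertices by distinct subsets of one well-linked set. The uncrossing in its proof is the usual one for linked branch-decompositions [GGW02].

**Lemma 6.1.** *If $\mathrm{cw}(G)=k>2$, then there are a well-linked set $W$, a set $Q$ of at least $k/4$ vertices, and a definable injection from $Q$ to the subsets of $W$.*

*Proof.* Say that $X'\subseteq X$ is *tight in* $X$ if $\rho(Z)\ge\rho(X')$ whenever $X'\subseteq Z\subseteq X$.

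In a split $X=X_1\cup X_2$ of minimum sum, both parts are tight in $X$. Indeed, suppose $X_1\subseteq Z\subseteq X$ and $\rho(Z)<\rho(X_1)$. The second inequality in (1), applied to $Z$ and $X_2$, gives $\rho(X-Z)<\rho(X_2)$. So $Z$ and $X-Z$ form a better split.

Tightness is also transitive. If $X'$ is tight in $X''$, $X''$ is tight in $X$, and $X'\subseteq Z\subseteq X$, then
$$\rho(Z)\ge\rho(Z\cap X'')+\rho(Z\cup X'')-\rho(X'')\ge\rho(X').$$

By Lemma 3.1, a greedy decomposition has a member $X'$ with $\tau(X')\ge k/2$. It is neither $V$ nor a singleton. Let $X$ be its nearest proper ancestor that has no split; one exists because $V$ has no split. Let $v$ be the vertex separated from $X$. Then $X'$ is tight in $X-\{v\}$. Let $W$ index a column basis of $A[X,V-X]$. It is well-linked by Lemma 3.2.

Let $R\subseteq X'$ index a row basis of $A[X',V-X']$. For $R\subseteq Z\subseteq X-\{v\}$, tightness gives
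$$\rho(Z)\ge\rho(Z\cap X')+\rho(Z\cup X')-\rho(X')\ge\rho(Z\cap X')\ge|R|.$$
Subsets of $X$ have the same cut-rank in $G[X\cup W]$ as in $G$. Applying Lemma 3.3 in that subgraph, we obtain $R\approx W'$ for some $W'\subseteq W\cup\{v\}$, witnessed by a set $U$.

Replace the diagonal entries of $A$ on $U$ by variables. The determinants of the submatrices $[U,U]$ and $[R\cup U,W'\cup U]$ become nonzero multilinear polynomials. For a variable $z$ and a nonzero multilinear polynomial $f_0+zf_1$, at most one of $f_0$, $f_0+f_1$, $f_1$ vanishes. These three correspond to setting $z=0$, setting $z=1$, and deleting the vertex from $U$. So one of the three operations keeps both determinants nonzero.

Treating the variables in turn, we obtain $U'\subseteq U$ and a matrix $\tilde A$ that differs from $A$ only on the diagonal, such that $\tilde A[U',U']$ and $\tilde A[R\cup U',W'\cup U']$ are nonsingular. For each row vector $x\in\mathbb F_2^R$ there are then unique $z\in\mathbb F_2^{U'}$ and $y\in\mathbb F_2^{W'}$ with
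$$(x,z)\,\tilde A[R\cup U',W'\cup U']=(y,0).$$
The map $x\mapsto y$ is injective and definable.

Send each $u\in X'$ to the coordinates of its row in the basis $R$, and then apply this map. This gives at least $k/2$ distinct values. Discarding the coordinate $v$ leaves at least $k/4$ distinct subsets of $W$. Let $Q$ contain one preimage of each. ∎

We use the Margulis–Gabber–Galil expanders [HLW06, Section 8]. Let $\Gamma_b$ be the 8-regular multigraph on $\mathbb Z_b^2$ that joins $(x,y)$ to
$$(x\pm2y,\,y),\quad(x\pm(2y+1),\,y),\quad(x,\,y\pm2x),\quad(x,\,y\pm(2x+1)).$$
There is an absolute constant $\eta\in(0,1)$ such that at least $\eta|S|$ edges leave every set $S$ of at most $b^2/2$ vertices.

*Proof of Theorem 1.4.* Let $k=\mathrm{cw}(G)$ be large, and take $W$ and $Q$ from Lemma 6.1. Use the order to identify $W$ with $\{0,\dots,r-1\}$. By Lemma 3.5 we can compare lengths of intervals. So the relations $i+l=n$ and $i+l=r+n$ on $W$ are definable.

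Let $b=2^j$ be the largest power of two with $b^2\le\eta|Q|/64$. Then $b^2=\Omega(k)$, and $j\le r$ because $|Q|\le2^r$. Consider the maps $\mathbb F_2^r\to\mathbb F_2^j$ given by
$$y\mapsto\Big(\beta_i+\sum_{l<r}\alpha_{i+l}\,y_l\Big)_{i<j}.$$
Each is definable, with two colors storing $\alpha$ and one storing $\beta$. For uniformly random $\alpha,\beta$ they form the standard pairwise independent family of hash functions.

Apply two independent maps of this form to the labels of $Q$, and read the outputs as binary numbers. This gives a map $f\colon Q\to\mathbb Z_b^2$ whose values are uniform and pairwise independent. By Chebyshev's inequality, each value is missed with probability at most $b^2/|Q|\le\eta/64$. Fix $f$ that misses at most $\eta b^2/64$ values.

Color one preimage of each attained value. Addition of binary numbers modulo $2^j$ is MSO-definable. So we can define on these vertices the simple graph $H$ that $\Gamma_b$ induces on the image of $f$.

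Every decomposition of $H$ has a member containing between one third and two thirds of its vertices. The smaller side of this cut has between $b^2/4$ and $b^2/2$ vertices. At least $\eta b^2/4$ edges of $\Gamma_b$ leave it, and at most $\eta b^2/8$ of them end outside $H$. In a graph of maximum degree $8$, a cut of rank $d$ has at most $8d$ nonzero columns, which are incident with at most $64d$ edges of $\Gamma_b$. So this cut has rank at least $\eta b^2/512$ in $H$.

By Lemma 3.2, $H$ has a well-linked set of size $\Omega(k)$. For a large enough constant $c$, this size is at least $g^2$. Apply Lemma 3.5 to $H$, then Lemma 3.6 with the given order, and finally Lemma 3.4. ∎

## 7 Discussion

In the language of [GPT22], Theorem 1.2 says that under C₂MSO transductions, cliquewidth is witnessed by the treewidth of sparse graphs with only a polynomial loss. We do not prove this for first-order logic, as conjectured there, nor for MSO on unordered graphs. Parity enters the proof of Theorem 1.2 only through the relation $\approx$. In particular, Theorem 1.3 and Lemma 3.1 show that plain MSO suffices whenever $\mathrm{cw}(G)\ge32r^6g^2$, where $r\ge1$ bounds the rankwidth of $G$.

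We have not optimized the exponent $278$. Section 6 uses the order only to express parity and to order two well-linked sets. A C₂MSO definition of such orders would therefore give the exponent $2$ for all graphs.

The necessary condition in Corollary 1.5 is not sufficient. Consider the bipartite incidence graph between an $m$-element set and all its subsets. It has $n=m+2^m$ vertices and cliquewidth at most $m+2$. Yet Theorem 1.3 produces from it all graphs on $n^{1/2-o(1)}$ vertices.
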